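\documentclass{article}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[a4paper,margin=25mm]{geometry}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{Def}[thm]{Definition}
\newtheorem{rmk}[thm]{Remark}
\numberwithin{equation}{section}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\tC}{\widetilde{C}}
\newcommand{\tD}{\widetilde{D}}
\DeclareMathOperator{\Pic}{Pic}

\title{The complement of an irreducible plane curve and its embedded topology
\footnotetext{2020 Mathematics Subject Classification. 14H50, 14E07, 32S50, 57K30.\\
{\bf Key words}: Zariski pairs, complements of plane curves, graph manifolds, Cremona transformations.}}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We ask how much of an irreducible plane curve can be recovered from the topology of its complement. We prove that the oriented complement determines the degree and the singularities. We also prove that the oriented exterior determines the embedded topology, except possibly for a special class of rational curves with one singular point. This class contains two curves of degree $24$ that have isomorphic complements and are not isotopic.
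\end{abstract}

\section{Introduction}

This paper compares the topology of the complement of a reduced curve $C$ in the complex projective plane $\PP^2$ with its {\it embedded topology}, by which we mean the pair $(\PP^2,C)$ up to homeomorphism. For an irreducible curve, the {\it combinatorics} consists of the degree and the topological types of the singular points. Curves that share their combinatorics but not their embedded topology form a {\it Zariski pair} (see \cite{ACT}).

The fundamental group of the complement does not detect all Zariski pairs. Amram, Bannai, Shirane, Sinichkin and Tokunaga \cite{ABSST} found a pair of conic-line arrangements of degree $7$ whose groups are both $\ZZ^3$. The homotopy type of the complement does not suffice either \cite{GB}. For an irreducible curve with cyclic group it depends only on the degree and the total Milnor number, by a result of Degtyarev (see \cite{RS}). There are even Zariski pairs of reducible curves with homeomorphic complements \cite{AC}. For irreducible curves this leaves two questions:
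\begin{enumerate}
\item Does the homeomorphism type of the complement determine the combinatorics?
\item Does it determine the embedded topology?
\end{enumerate}

The analogue of the first question for line arrangements was settled by Jiang and Yau \cite{JY}, using the theory of graph manifolds of Waldhausen \cite{Wal} and Neumann \cite{Neu}. The same theory shows that a curve together with its neighborhood determines the combinatorics (see \cite{Shi}). The complement gives less information, since it does not tell us which part of the boundary manifold belongs to the curve and which part to the singular points.

The second question is the analogue of the knot complement problem, solved by Gordon and Luecke \cite{GL}. It has been treated for particular reducible curves in \cite{ACM,GB}. Its algebraic version is Yoshihara's conjecture \cite{Yos} that irreducible curves with isomorphic complements are projectively equivalent. That conjecture was disproved by Blanc \cite{Bla}, and there are further counterexamples in \cite{Cos,Hem}. In particular, a homeomorphism of complements need not extend to the plane.

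We write $U_C=\PP^2\setminus C$. The {\it exterior} $X_C$ is the complement of an open regular neighborhood of $C$. Both carry the complex orientation, which every homeomorphism of $\PP^2$ preserves. Let $s(C)$ be the self-intersection of the strict transform of $C$ in the minimal resolution whose total transform has simple normal crossings. We call an irreducible curve $C$ {\it exceptional} if it has all of the following properties:
\begin{enumerate}
\item $C$ is rational and $s(C)\le-2$.
\item $C$ has exactly one singular point, with at least two and at most nine branches.
\item Some Cremona transformation contracts $C$ and is an open embedding on $U_C$.
\end{enumerate}

\begin{thm}\label{main}
Let $C$ and $D$ be irreducible plane curves.
\begin{enumerate}
\item[\rm(1)] If there is an orientation-preserving homeomorphism $U_C\to U_D$, then $C$ and $D$ have the same combinatorics.
\item[\rm(2)] If there is an orientation-preserving homeomorphism $X_C\to X_D$ and $C$ is not exceptional, then $C$ and $D$ have the same embedded topology.
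\item[\rm(3)] If $U_C$ and $U_D$ are isomorphic varieties and $C$ is not exceptional, then $C$ and $D$ are ambient isotopic. This fails for two exceptional curves of degree $24$.
\end{enumerate}
\end{thm}

Part (2) covers every irreducible curve that is non-rational, or has at least two singular points, or is cuspidal. Thus the oriented exterior separates every Zariski pair of such curves. We have not decided whether (2) holds for exceptional curves. The two curves in (3) are complex conjugate, so they do not answer this question.

For most curves, we turn a homeomorphism of complements into a Cremona transformation and study it through the arithmetic of its resolution graph. This method fails for certain rational curves with at most two singular branches, and for them we use $\PP^1$-fibrations. The pair in (3) is distinguished by a version of the splitting type of \cite{Ban,ABSST}. We apply it to an auxiliary curve that is not a component of $C$ but is visible in the homology of a triple cover.

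Section~\ref{sec:bd} collects facts on resolution graphs, boundary manifolds and realization spaces. Section~\ref{sec:cr} deals with Cremona transformations, and Section~\ref{sec:rat} with rational curves having at most two singular branches. Section~\ref{sec:proof} combines these results to prove the positive statements of Theorem~\ref{main}. The example of degree $24$ is given in Section~\ref{sec:ex}.

\section{Resolution graphs and boundary manifolds}\label{sec:bd}

In this section we fix notation and recall the tools we need. We refer to \cite{EN} for resolution graphs and to \cite{AFW} for $3$-manifolds.

\subsection{Determinants}

For a weighted dual graph $\Gamma$, let $\det\Gamma$ be the determinant of minus the intersection matrix, with $\det\emptyset=1$. A {\it rupture vertex} is one of positive genus or of valency at least three. The other vertices form chains. A chain with a free end is a {\it twig}. A chain between rupture vertices, possibly empty, is a {\it connecting chain}. In a tree, the components of $\Gamma\setminus v$ are the {\it arms} of $v$.

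Let $\Gamma$ be the exceptional graph of a sequence of blow-ups over a smooth point, so that $\det\Gamma=1$. A {\it curvette} at $v$ is a branch whose strict transform meets $v$ transversally at a general point. Let $\ell(u,v)$ be the multiplicity of its total transform along $u$. We use the following standard facts.
\begin{itemize}
\item[(F1)] $\ell(u,v)=\det(\Gamma\setminus[u,v])$, where $[u,v]$ is the path from $u$ to $v$. For $u\ne v$ we have $\ell(u,u)\ell(v,v)-\ell(u,v)^2=\det(\Gamma\setminus\{u,v\})$.
\item[(F2)] At most two arms of $v$ contain a curve created before $v$. These {\it old} arms have coprime determinants greater than $1$. Every other arm has determinant $1$ and contains a $(-1)$-curve.
\item[(F3)] The topological type of a singularity is determined by its splice diagram, which records the rupture vertices, the determinants of their arms and the positions of the branches. The Milnor number satisfies A'Campo's formula $\mu-1=\sum_v(\mathrm{val}(v)-2)m_v$. Here $m_v$ is the multiplicity along $v$, and valencies count the branches.
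\end{itemize}

A {\it tower} is a sequence of blow-ups in which each center lies on the latest exceptional curve. Let $E$ be the last curve and put $R=\Gamma\setminus E$. All weights of $R$ are at most $-2$. The graph $\Gamma$ has rupture vertices $w_1,\dots,w_q$ on a path ending at $w_{q+1}=E$. For $i\le q$, the old arms of $w_i$ are a twig of determinant $p_i$ and an arm of determinant $a_i$. The latter is a twig if $i=1$ and contains $w_{i-1}$ otherwise. We write $R=R_1\sqcup R_2$, where $R_1$ contains $w_1,\dots,w_q$ and $R_2$ is a possibly empty chain. Put
\[
n=a_{q+1}=\det R_1,\qquad r=p_{q+1}=\det R_2,\qquad N=rn .
\]
The pairs $(p_i,a_i)$, of which the first is unordered, determine $(\Gamma,E)$. The chain between $w_i$ and $w_{i+1}$ has determinant $\Delta_i$, and the log discrepancy of $w_i$ is $A_i$, where
\begin{equation}\label{rec}
\Delta_i=a_{i+1}-p_ip_{i+1}a_i\ge1,\qquad A_1=a_1+p_1,\qquad A_{i+1}=p_{i+1}A_i+\Delta_i .
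\end{equation}
Put $e=A_{q+1}-1$. Then $N-e$ is twice the $\delta$-invariant of a curvette at $E$. In particular, it is even.

If $q\ge1$ and $w_q$ is adjacent to $E$, then $w_q$ is not a rupture vertex of $R$. In that case we put $h=q-1$ and $m=p_q$, and we have $n=1+rma_q$. Otherwise we put $h=q$ and $m=1$. In both cases let $u=rm^2$. For $i\le h$, let $b_i$ be the determinant of the third arm of $w_i$ in $R_1$. For $i=h$ this arm is a twig, which we call the {\it exit twig}.

\begin{lemma}\label{tower}
If $h=0$, then $(\Gamma,E)$ is determined by $e$ and the set $\{r,n\}$. If $h\ge1$, then
\[
n=b_i+u\,a_ip_i(p_{i+1}\cdots p_h)^2\quad(1\le i\le h),\qquad me+1=uA_h+b_h .
\]
\end{lemma}
\begin{proof}
Let $h=0$. If $m=1$, then $e=r+n-1$. If $m>1$, then $n=1+rma_1>r$ and $e=r(m+a_1)<r+n-1$. In both cases the pairs are determined.

For $h\ge1$, the first formula is (F1) for $w_i$ and $E$. The second is \eqref{rec} if $m=1$. If $m>1$, it follows from $e=r(mA_h+\Delta_h)$ and $b_h=1+rm\Delta_h$.
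\end{proof}

\subsection{Boundary manifolds}

Let $C$ be irreducible of degree $d$ and geometric genus $g$. Let $Z_C\to\PP^2$ be the resolution that defines $s=s(C)$, with total transform $B_C$ and strict transform $\tC$. The components of $B_C$ form a basis of $\Pic(Z_C)\otimes\QQ$. Let $\beta$ be the total number of branches at the singular points. The boundary $M_C$ of a regular neighborhood of $C$ is the plumbed manifold of $B_C$, and
\begin{equation}\label{b1}
b_1(M_C)=2g+\beta-\#\mathrm{Sing}(C)=(d-1)(d-2)-\textstyle\sum_p\mu_p .
\end{equation}

An orientation-preserving homeomorphism $U_C\to U_D$ forces $\deg C=\deg D$, because $H_1(U_C)=\ZZ/d$. On the ends it induces an orientation-preserving homotopy equivalence $M_C\to M_D$. If these manifolds are aspherical, the equivalence is homotopic to a homeomorphism. Moreover, a closed orientable prime $3$-manifold other than a lens space is determined by its fundamental group \cite[\S2.1]{AFW}.

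In a plumbed manifold, each rupture vertex gives a Seifert piece. A twig gives an exceptional fiber whose order is the absolute value of its determinant. A connecting chain gives a torus on which the two fibers have intersection number equal to its determinant. Suppose that all these orders are at least $2$ and all these intersection numbers are nonzero. Then the tori form the JSJ decomposition, with one proviso. A piece over a disk with two cone points of order $2$ has a second fibration, and this matches the adjacent piece if the corresponding arm has determinant $0$.

This cannot happen in a negative definite graph. By (F2), the only other graph for which we need to check it is $B_C$ for a rational curve with a single cusp, where $r=2$, $s=-2$ and $q\ge1$. There the arm has determinant $2-2\Delta_q$. If $\Delta_q=1$, then $d^2=s+N$ and $(d-1)(d-2)=N-e$ give $a_qp_q=(d/2)^2$ and $A_q=3d/2$. So $a_qp_q-(A_q-1)$ is odd, which is impossible for the tower ending at $w_q$.

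\begin{Def}
A normal crossing divisor is {\it taut} if its graph has a rupture vertex and all non-rupture vertices have weight at most $-2$. A singular rational curve is {\it special} if its singularities are of one of the following types:
\begin{enumerate}
\item[(A)] a single cusp, with $s\ge-1$;
\item[(B)] two cusps;
\item[(C)] a single point with two branches, with $s\ge0$.
\end{enumerate}
Here a cusp is any singular point with one branch.
\end{Def}

If $C$ is singular and not special, then $B_C$ becomes taut after we contract $(-1)$-curves in connecting chains. We call the result the {\it taut model}. The only curves contracted are those over ordinary double points, unless $g=0$, $\beta=2$ and $s=-1$. The next statement is a form of Neumann's theorem \cite{Neu}. We recall its proof, following \cite{PP}.

\begin{prop}\label{taut}
Let $C$ and $D$ be singular and not special. Then $M_C$ and $M_D$ are aspherical. Any orientation-preserving homeomorphism $M_C\to M_D$ induces an isomorphism of the weighted graphs of the taut models. It extends to a homeomorphism of the plumbed neighborhoods that maps each component to the corresponding component.
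\end{prop}
\begin{proof}
If there is no connecting chain, then $C$ is rational and has a single cusp with one Puiseux pair. By \cite{FLMN}, the condition $s\le-2$ leaves only the cusps $(3,22)$ and $(6,43)$. So $M_C$ is Seifert fibered over a hyperbolic orbifold. In all other cases $M_C$ is Haken. Hence the homeomorphism is isotopic to one that maps pieces to pieces and fibers to fibers \cite{Wal,Sco,BO}.

Adjacent fibers have positive intersection number in both manifolds. So the orientations of the fibers are either all preserved or all reversed. On the torus of a connecting chain, the two fibers span a cone in $H_1$. The weights are at most $-2$, so the meridians of the curves of the chain are the lattice points on the compact edges of the convex hull of the nonzero lattice points of this cone. The same holds for a twig, with one fiber replaced by the suitably oriented meridian of the solid torus.

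All meridians are therefore preserved up to a common sign. This determines the weights of the chains and then the weights of the rupture vertices. After a further isotopy, the map respects the circle bundles over all components and is linear on the plumbing tori. It now extends radially.
\end{proof}

\subsection{The realization space}

\begin{lemma}\label{conn}
Let $C$ be rational with $s(C)\ge-1$. Then every curve with the same combinatorics is ambient isotopic to $C$.
\end{lemma}
\begin{proof}
The sequences of blow-ups with the same proximity relations as $Z_C\to\PP^2$ are parametrized by an irreducible variety. Indeed, each center is either a prescribed point or moves in an open subset of a surface or of an exceptional curve. Let $\mathcal L$ be the line bundle of class $\tC$ on this family of surfaces.

If $|\mathcal L|$ contains a smooth rational curve, the sequence $0\to\mathcal O\to\mathcal L\to\mathcal O_{\PP^1}(s)\to0$ shows that $\mathcal L$ has no higher cohomology. Over the open set where the higher cohomology vanishes, the linear systems form a projective bundle. The smooth irreducible members that have normal crossings with the exceptional divisor form an open subset of this bundle, and this subset is connected. A path in it gives a family of normal crossing pairs. The family is topologically trivial, and a trivialization descends to $\PP^2$.
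\end{proof}

\section{Cremona transformations}\label{sec:cr}

The isomorphism in Proposition~\ref{taut} need not send $\tC$ to $\tD$. In this section we study the Cremona transformations that account for this.

\begin{prop}\label{crem}
Let $\varphi:U_C\to U_D$ be an isomorphism that does not extend to an automorphism of $\PP^2$. Suppose that $C$ is singular and not of type {\rm(A)}. Then $C$ is rational, has exactly one singular point, and has the same combinatorics as $D$. If $s(C)\le-2$, then $C$ is exceptional.
\end{prop}

\subsection{Two towers}

We begin as in \cite{Bla,Hem}. Let $\pi,\pi':Z\to\PP^2$ be the minimal resolution of $\varphi$. In this section $\tC$ and $\tD$ denote the strict transforms on $Z$, and we write $\pi^{-1}(C)=\pi'^{-1}(D)=\tC+\tD+R$. By minimality $R$ contains no $(-1)$-curve. So $\pi$ is a tower with last curve $\tD$, and $\pi'$ is a tower with last curve $\tC$. Hence $C$ is rational with one singular point. We use the notation of Section~\ref{sec:bd} for $\pi$, and primes for $\pi'$. Put $k=\tC\cdot\tD$. Since $C$ is not of type (A), we have $k\ge1$ or $R_2\ne\emptyset$.

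Let $M$ be the multiplicity of $\pi^*C$ along $\tD$, and let $H$ be the pull-back of a line by $\pi$. Project $\Pic(Z)\otimes\QQ$ to the orthogonal complement of $R$. There we have
\[
\tC^2=\tD^2=-1/N,\qquad \tC=dH-M\tD,\qquad K_Z=-3H+e\tD .
\]
It follows that $M^2-Nd^2=1$, and so $M'=M>1$. Computing $K_Z\cdot\tC$ gives $3dN=eM+e'$, and by symmetry $3dN=e'M+e$. Thus $e=e'$. In terms of the integer $w=(9N-e^2)/2$ we obtain
\begin{equation}\label{pell}
3dN=e(M+1),\qquad w(M+1)=9N,\qquad w(M-1)=e^2 .
\end{equation}

\begin{lemma}\label{sym}
The two towers have the same pairs $(p_i,a_i)$.
\end{lemma}
\begin{proof}
If $R$ has no rupture vertex, this follows from Lemma~\ref{tower}. Otherwise the towers share $R_1$, $R_2$ and $h\ge1$. If they have the same exit twig, then $a_i,p_i,b_i$ agree for $i\le h$. Lemma~\ref{tower} then gives $m=m'$, and we are done. If $h\ge2$ and the exit twigs are the two twigs at $w_h$, then the formula for $\Delta_{h-1}$ gives $p_h=p_h'=b_h$, and we conclude in the same way.

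In the remaining case, we may name the twigs at $w_1$ so that the exit twig of $\pi'$ has determinant $a_1$. The first $h$ pairs of $\pi'$ are then $(p_h,b_h),\dots,(p_1,b_1)$. Put $P=p_1\cdots p_h$ and $x=rmm'P$. We have $M=\sum_v(\tC\cdot v)\,\ell(v,\tD)$. By (F1), $R_1$ contributes $x$ to this sum, while $\tD$ and $R_2$ contribute multiples of $n$. So
\[
M=x+jn\quad\text{for some integer } j\ge1 .
\]
Since $M^2\equiv1\pmod n$, the number $G=(x^2-1)/n$ is a positive integer. Solving the first equations of Lemma~\ref{tower} for the two towers, we find
\begin{equation}\label{ab}
Ga_i=u'p_i(p_1\cdots p_{i-1})^2-1,\qquad Gb_i=up_i(p_{i+1}\cdots p_h)^2-1,\qquad G\Delta_i=p_ip_{i+1}-1\quad(i<h).
\end{equation}
It therefore suffices to show that $m=m'$ and that $(p_1,\dots,p_h)$ is a palindrome.

By \eqref{rec} and induction, $GA_i+p_i+1=(G+u'+1)p_1\cdots p_i$. Put $\sigma=(G+u+1)/m$ and $\sigma'=(G+u'+1)/m'$. The last equation of Lemma~\ref{tower} becomes $Ge=x\sigma'-\sigma$, and by symmetry $Ge=x\sigma-\sigma'$. Hence $\sigma=\sigma'$, and $e=\sigma t$ with $t=(x-1)/G$. We also have
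\[
N=r(x+1)t,\qquad M+1=(x+1)(1+jt),\qquad M-1=t\bigl(G(1+jt)+2j\bigr).
\]
Substituting in \eqref{pell}, we see that $\kappa=9r/(1+jt)=9r-jw$ is a positive integer, and that
\begin{equation}\label{key}
\sigma^2=9rG+2j\kappa,\qquad j\kappa t=9r-\kappa<9r .
\end{equation}

{\it Suppose that $m\ne m'$.} Then $\sigma=\sigma'$ gives $G+1=rmm'$. So $\sigma=r(m+m')$ and $t=P+(P-1)/G>2$. Put
\[
F=(m+m')^2-9mm'=(m-m')^2-5mm'.
\]
By \eqref{key}, $9+rF=2j\kappa/r$ lies strictly between $0$ and $9$. The integer $F$ is a square modulo $9$ and modulo $5$, so $F=-5$ and $r=1$. Then $j\kappa=2$ and $t\in\{4,7/2\}$. This forces $P=3$ and $G\in\{2,4\}$. So $mm'\in\{3,5\}$ and $F\in\{-11,-9\}$, a contradiction.

{\it Suppose that $m=m'$ and the sequence is not a palindrome.} Put $f=j\kappa m^2$. Then \eqref{key} gives
\begin{equation}\label{key2}
(G+u+1)^2=9uG+2f,\qquad f(P-1)<9G .
\end{equation}
Since $2$ is not a square modulo $3$, we have $f\ge2$, and so $P-1<5G$. By \eqref{ab}, each product $p_ip_{i+1}$ is at least $L=\max(4,G+1)$. If $h\ge4$, then $P\ge L^2$. If $h=3$, then $p_1\ne p_3$ and $p_1\equiv p_3\pmod G$, so $P\ge(G+2)L$. Both bounds contradict $P-1<5G$.

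Finally, let $h=2$. By \eqref{ab}, $up_1\equiv up_2\equiv p_1p_2\equiv1\pmod G$. With $p=\min(p_1,p_2)$ we get $p^2\equiv1\pmod G$ and $P\ge p(p+G)\ge(p+1)G+1$. Hence $f=2$ and $p\le3$, so $G$ divides $3$ or $8$. The case $G=1$ is excluded because $P\ge6$. As a quadratic equation in $u$, the equation in \eqref{key2} has discriminant $45G^2-36G+16$. For $G=2,3,4,8$ this equals $124$, $313$, $592$, $2608$, and none of these is a square.
\end{proof}

\subsection{Proof of Proposition \ref{crem}}

By Lemma~\ref{sym}, some automorphism of the weighted graph $R$ takes the neighbors of $\tD$ to the neighbors of $\tC$. Every automorphism of $R$ has order at most two. This holds because the components of $R$ have different determinants, and so do the two old twigs at $w_1$. So the automorphism exchanges the two sets of neighbors.

The curves $\tC$ and $\tD$ are smooth and meet $R$ transversally at smooth points of $R$. At each of their common points, the blow-ups needed to reach normal crossings are therefore symmetric in $\tC$ and $\tD$. We obtain a common embedded resolution of $C$ and $D$ whose graph has an automorphism exchanging their strict transforms. Hence $C$ and $D$ have the same combinatorics.

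Now let $s(C)\le-2$. Since $\tC^2=-1$, the divisor $\tC+\tD+R$ does not have normal crossings. So $k\ge1$ and $\beta\le k+1$. By \eqref{pell} we have $kN<M<9N$, and hence $\beta\le9$.

Suppose that $\beta=1$. Then $R$ is connected, and $\tC$ and $\tD$ meet the same component $v_0$ of $R$. We have $\ell(v_0,\tD)=N-1$ and $\ell(v,v_0)=\ell(v,\tD)$ for all $v\in R$. So $M+1=(k+1)N$ and $w(k+1)=9$. The value $w=3$ would give $e^2\equiv3\pmod9$. Hence
\[
w=1,\qquad k=8,\qquad e^2=9N-2,\qquad d=3e .
\]
The semigroup $S_0$ of a curvette at $\tD$ is generated by numbers $\ell(v,\tD)$ with $v\in R$, and it has $(N-e)/2$ gaps. A curvette at such a vertex $v$ meets $C$ with multiplicity $9\ell(v,\tD)$. So the semigroup $S$ of the cusp of $C$ contains $9S_0$. Write $e=3l+c$ with $l\ge0$ and $c\in\{4,5\}$. Then
\[
\#(S\cap[0,ld])\ \ge\ \frac{le+1}{3}-\frac{N-e}{2}\ =\ \frac{(l+1)(l+2)}2+\frac13 .
\]
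But Borodzik and Livingston \cite{BL} proved that $\#(S\cap[0,ld])=(l+1)(l+2)/2$ for $0\le l\le d-2$, for every rational curve of degree $d$ with a single cusp. Hence $\beta\ge2$, and $C$ is exceptional. \qed

\section{Rational curves with at most two singular branches}\label{sec:rat}

This section treats the special curves. Throughout it, $C$ and $D$ have the same degree $d\ge4$, and there is an orientation-preserving homotopy equivalence $M_C\to M_D$.

We use two standard facts on a singular fiber of a $\PP^1$-fibration (see \cite[\S4]{Fuj}).
\begin{itemize}
\item[(R1)] Suppose that the fiber has only one $(-1)$-curve $A$. Then it has exactly two components of multiplicity one. They are ends of its graph and differ from $A$. If the fiber is a chain, the two sides of $A$ have equal determinants. Otherwise these two components end two twigs of equal determinant at one rupture vertex, and $A$ lies on neither twig.
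\item[(R2)] Given two disjoint sections, the components of the fiber that are not on the chain joining them can be contracted to smooth points of that chain.
\end{itemize}

\subsection{One cusp}

Let $C$ be rational with a single cusp. Its resolution is a tower whose last curve $E=w_{q+1}$ meets $\tC$, and $d^2=s+rn$.

\begin{lemma}\label{equal}
If $s\ge-1$, then $M_C$ is the boundary of a negative definite tree with weights at most $-2$ when $s\ne0$, and the connected sum of the boundaries of $R_1$ and $R_2$ when $s=0$. If one of these trees is not a chain, then its last rupture vertex carries two twigs of equal determinant. This vertex is $w_{q+1}$ if $s>0$, and $w_q$ if $s=-1$ and $q\ge1$.
\end{lemma}
\begin{proof}
We first make an end of the boundary a $0$-curve. If $s>0$, we blow up $s$ times the point where the strict transform of $\tC$ meets the rest of the boundary. If $s=-1$, we contract $\tC$, so that $E^2=0$. Elementary transformations at $E$ raise the weight of the next curve of $R_2$ to $0$ and lower the weight of the other neighbor of $E$. We repeat this along $R_2$ until we reach its end.

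The $0$-curve at the end is a fiber of a $\PP^1$-fibration, and its neighbor is a section. The rest of the boundary consists of one tree if $s\ne0$, and of $R_1$ and $R_2$ if $s=0$. These trees have weights at most $-2$ and lie in distinct fibers. By the plumbing calculus, $M_C$ is the connected sum of their boundaries.

The boundary components form a basis of $\Pic\otimes\QQ$. So each singular fiber has exactly one component outside the boundary, and this is its only $(-1)$-curve. By (R1), the section meets an end of each tree. The vertices named in the statement have two arms not containing the section, so they are not ends. They are therefore rupture vertices of the tree. The claim on twigs now follows from (R1) and the connectedness of the boundary.
\end{proof}

\begin{prop}\label{one}
If $C$ is of type {\rm(A)} and $D$ has a single cusp, then the two cusps have the same topological type.
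\end{prop}
\begin{proof}
The group $\pi_1(M_C)$ is cyclic exactly when $s=-1$ and $q=0$. In this case $rn=d^2+1$ and $(r-1)(n-1)=(d-1)(d-2)$ determine the cusp. The group is a nontrivial free product exactly when $s=0$.

Assume that we are in neither case. Put $(h,u)=(q,r^2)$ if $s=-1$, and $(h,u)=(q+1,1)$ otherwise. Put $b=d^2-ua_hp_h$, and use primes for $D$. The manifolds $M_C$ and $M_D$ are homeomorphic. The pieces of $M_C$ form a row and correspond to $w_1,\dots,w_h$. Their exceptional fibers have orders $a_1,p_1,\dots,p_h,|b|$, and adjacent fibers have intersection numbers $\Delta_i$. The same description holds for $D$, whatever $s(D)$ is.

By Lemma~\ref{equal}, the last piece of $M_C$ has two equal orders, whereas $a_1$ and $p_1$ are coprime. So the homeomorphism does not reverse the row. Thus $|b|=|b'|$ and $(p_i,a_i)=(p_i',a_i')$ for $i\le h$. This also holds for $h=1$, where the three orders contain only one coprime pair of values. Since $b>0$, we have $d^2>a_hp_h$. This excludes $s(D)\le-2$, so $b'=b$ and $u'=u$. If $u>1$, the last pair is determined by $r^2=u$ and $rn=d^2+1$.

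Now let $s=0$, so that $s(D)=0$ as well. The free factors of the group determine $\{r,n\}$, and $e=N-(d-1)(d-2)$. If $R_1$ and $R_2$ are chains, we apply Lemma~\ref{tower}. Otherwise the boundary of $R_1$ is the only summand that is not a lens space. The section $E$ meets an end of $R_1$, so $w_q$ is a rupture vertex of $R_1$. The argument above then recovers the pairs with $i\le q$ from this summand.
\end{proof}

\subsection{Two cusps}

\begin{prop}\label{two}
If $C$ is of type {\rm(A)} or {\rm(B)}, then $C$ and $D$ have the same combinatorics.
\end{prop}
\begin{proof}
By \eqref{b1}, $D$ is rational and cuspidal. If it had three or more cusps, then $M_D$ would be Haken and its JSJ tree would have a vertex of valency at least three. This is not the case for $M_C$. By Proposition~\ref{one} and symmetry, we may assume that $C$ has two cusps. Then $M_C\cong M_D$.

Call a torus {\it meridional} if it divides the manifold into the exteriors of two nontrivial knots in $S^3$ with the same meridian. The meridian of such an exterior is unique \cite{GL}. The torus of $\tC$ in $M_C$ is meridional.

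A JSJ torus inside the exterior of the link of a cusp is never meridional. Indeed, it bounds the exterior of a companion knot, with winding number $\nu\ge2$. The first homology of the other side is generated by the meridian $\mu$ of the curve and the longitude $\lambda$ of the companion, with the relation $d^2\mu+\nu\lambda=0$. Filling along the meridian $\nu\mu$ of the companion gives a group of order $\nu^2$, so the result is not $S^3$.

Unless $D$ has two cusps and $s(D)=0$, every incompressible torus of $M_D$ is isotopic to a JSJ torus. It follows that $D$ has two cusps. If $s(D)\ne0$, the tori of $\tC$ and $\tD$ correspond, and so do the links. The same holds if $s(C)\ne0$.

Let $s(C)=s(D)=0$. The two pieces next to $\tC$ merge into a single piece. It is the only piece containing an incompressible torus that is not isotopic to a JSJ torus. A cusp with several Puiseux pairs gives a boundary torus of this piece. Its link is recovered from the companion behind that torus and the slope of the fiber.

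If exactly one cusp has a single pair, that pair consists of the two remaining orders of exceptional fibers. If both cusps have a single pair, we know the four orders $c_1,\dots,c_4$, and $d^2=c_1c_2+c_3c_4$. A second pairing with $d^2=c_1c_3+c_2c_4$ gives $(c_1-c_4)(c_2-c_3)=0$, so it describes the same cusps.
\end{proof}

\subsection{One point with two branches}

Let $C$ be rational with a single singular point that has two branches, and let $\Gamma$ be the exceptional graph. The graph of $B_C$ has one cycle. Let $v_1,\dots,v_h$ be the rupture vertices on the cycle, in their order along $\Gamma$. Let $\Delta_i$ be the determinant of the chain between $v_i$ and $v_{i+1}$.

The arms of $v_i$ that leave the cycle are its {\it side arms}. They contain no $(-1)$-curve, so they are old. A side arm is either a twig or a {\it tail}. A tail contains the first exceptional curve and corresponds to the exterior of a nontrivial algebraic knot. There is at most one tail.

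Let $z_i$ be the product of the determinants of the side arms of $v_i$. Let $\lambda_i$ and $\rho_i$ be the determinants of its left and right arms in $\Gamma$. By (F1) and (F2),
\begin{equation}\label{edge}
\min(\lambda_i,\rho_i)=1,\qquad \rho_i\lambda_{i+1}-z_iz_{i+1}\lambda_i\rho_{i+1}=\Delta_i ,
\end{equation}
and $\lambda_i=\rho_i=1$ if $v_i$ has two side arms. Let $m_i$ be the multiplicity of $C$ along $v_i$. If every $v_i$ has one side arm, A'Campo's formula reads
\begin{equation}\label{acampo}
d^2-3d=\textstyle\sum_i\gamma_im_i,\qquad \gamma_i=1+(\mu_i-1)/z_i .
\end{equation}
Here $\mu_i=0$ for a twig, and $\mu_i\ge2$ is the Milnor number of the knot for a tail. By (F3), our task is to recover the side arms and the numbers $\lambda_i,\rho_i$.

The last exceptional curve is a rupture vertex meeting $\tC$. So $\tC$ is an end of the {\it closing chain} from $v_h$ to $v_1$, and the other weights of this chain are at most $-2$. The determinant $\Delta_0$ of the closing chain is positive exactly when $s\le-1$. It is zero exactly when the chain is $\tC$ alone and $s=0$.

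If the two chains adjacent to $v_i$ have nonzero determinants, let $e_i$ be the weight of $v_i$ after we eliminate these chains and the side arms from the intersection matrix. This is the Euler number of the piece of $v_i$, taken with respect to the adjacent fibers on the cycle and the longitude of a tail. So it is an invariant of the oriented manifold $M_C$.

\begin{lemma}\label{toric}
Suppose that a non-exceptional curve $\Lambda\subset Z_C$ and a chain in $\Gamma$ form a cycle. Suppose also that a birational morphism to a smooth toric surface maps this cycle isomorphically onto the toric boundary. Then at most two arms leave the cycle, and they leave it at distinct vertices.

Assume that there are two such arms, at $v$ and $v'$, with determinants $z$ and $z'$. Let $\Delta$ be the determinant of the chain between $v$ and $v'$ in $\Gamma$. Define integers $\alpha,\alpha'$ as follows: after these arms are eliminated, the weights of $v$ and $v'$ are their toric weights minus $\alpha/z$ and $\alpha'/z'$. Then $z,z',\alpha,\alpha',\Delta$ determine the determinants of all arms of $v$ and $v'$, up to one ambiguity. If $z=z'$, $\alpha=\alpha'$ and both arms are twigs, then $v$ and $v'$ may be exchanged.
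\end{lemma}
\begin{proof}
The curve $\Lambda$ and the exceptional curves form a basis of $\Pic(Z_C)\otimes\QQ$. Comparing Picard numbers, we see that exactly two contracted curves are not exceptional over $\PP^2$. Each connected component of the contracted locus contains a $(-1)$-curve, which must be one of these two. So at most two arms leave the cycle. If both left it at one vertex, a nonconstant monomial of order zero along that vertex would give a linear relation among the curves of the cycle. This is impossible.

Let $x,x'$ be the determinants of the arms of $v,v'$ that face each other, and let $y,y'$ be those of the arms that face $\Lambda$. The determinant of a toric chain is the determinant of the two rays that bound it. Expanding in the two modified diagonal entries gives
\[
x=\alpha'\Delta y'-z'y,\qquad x'=\alpha\Delta y-zy',\qquad
1=\det\Gamma=\alpha\alpha'\Delta yy'-\alpha z'y^2-\alpha'zy'^2 .
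\]
By (F1) and (F2), we have $xx'>1$ and $\min(x,y)=\min(x',y')=1$. So one of the following holds:
\begin{enumerate}
\item[(i)] $y=y'=1$, and $\alpha\alpha'\Delta=1+\alpha z'+\alpha'z$;
\item[(ii)] $y=x'=1$, $\alpha'y'=1+\alpha z'$, and $\alpha\alpha'\Delta=\alpha'+z+\alpha zz'$;
\item[(iii)] the same as (ii) with $v$ and $v'$ exchanged.
\end{enumerate}
Each case has at most one solution. If (i) and (ii) both have a solution, then $(z-1)(1+\alpha z'-\alpha')=0$, and the two solutions coincide. The same applies to (i) and (iii). If (ii) and (iii) both have a solution, then $(\alpha-\alpha')(zz'-1)=z'-z$. Since $z,z'\ge2$, this gives $z=z'$ and $\alpha=\alpha'$. In case (ii), $v$ is created after $v'$, so the arm leaving the cycle at $v$ is a twig. In case (iii) the same holds at $v'$.
\end{proof}

\begin{prop}\label{branch}
If $C$ is of type {\rm(C)}, then $C$ and $D$ have the same combinatorics.
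\end{prop}
\begin{proof}
The manifolds $M_C$ and $M_D$ are Haken, so they are homeomorphic as oriented manifolds.

\smallskip\noindent
{\it Step 1: $D$ has no cusp.} By \eqref{b1}, $D$ is rational, and it has one point with two branches and possibly some cusps. A cusp would give a separating JSJ torus bounding a knot exterior whose first homology is generated by the adjacent fiber. In $M_C$, a separating JSJ torus bounds a knot exterior inside the tail, and its other side has $b_1=2$. The class of the adjacent fiber is then the determinant of an old arm, which is greater than $1$. So $D$ has no cusp.

\smallskip\noindent
{\it Step 2: the sign of $\Delta_0$ is the same for $C$ and $D$.} Suppose that $\Delta_0<0$. After blowing up double points of the cycle, we may assume that $\tC$ is a $0$-curve with a neighbor $S$ in the closing chain. Elementary transformations at $\tC$ make $S^2=2$, and we then blow up both double points on $S$. Now $S$ is a fiber, its two neighbors are disjoint sections, and the rest of the boundary lies in one fiber. We apply (R2) to that fiber and contract the other singular fibers to smooth ones, keeping the sections disjoint. The result is toric. Hence Lemma~\ref{toric} applies on $Z_C$ with $\Lambda=\tC$. In particular $h\le2$, and each $v_i$ has one side arm.

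It follows that, for $\Delta_0<0$, every non-separating incompressible torus is isotopic to a JSJ torus. This is false for $\Delta_0=0$, where the fibers of $v_h$ and $v_1$ agree with opposite orientations across the torus of $\tC$. Finally, $\Delta_0>0$ holds exactly when the fibers of all JSJ pieces can be oriented so that adjacent fibers intersect positively. So the oriented manifold determines the sign of $\Delta_0$. It also determines $h$ and the collection of side arms, where a twig is recorded only by its determinant.

\smallskip\noindent
{\it Step 3: the cases $h=1$ and $\Delta_0<0$.} Let $h=1$. If there are two side arms, then $\lambda_1=\rho_1=1$. If there is one, then \eqref{acampo} determines $m_1=z_1(\lambda_1+\rho_1)$, and hence $\{\lambda_1,\rho_1\}$.

Let $\Delta_0<0$ and $h=2$. In the toric model, $\Delta_0=-\Delta_1$, $e_1=-\alpha/z_1$ and $e_2=-\alpha'/z_2$. So Lemma~\ref{toric} determines the splice diagram.

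\smallskip\noindent
{\it Step 4: the case $\Delta_0=0$ and $h\ge2$.} Now $\tC$ is a fiber, $v_1$ and $v_h$ are sections, and $\lambda_1=\rho_h=1$. If the sections meet, we blow up their common point. The rest of the cycle lies in a fiber $F_0$. Counting the Picard number shows that one fiber has two components outside the boundary, and that every other fiber except $\tC$ has one.

Consider a singular fiber other than $F_0$ with one component outside the boundary. By (R1) and the uniqueness of the cycle, it is a chain. It consists of a twig at $v_1$ and a twig at $v_h$ of equal determinant, joined by a $(-1)$-curve. We call these twigs {\it matched}. By (R2), each side arm inside $F_0$ uses up one component outside the boundary. By (F2), at most one of $v_1,v_h$ has two side arms. There are three cases, and $M_C$ tells them apart.

(a) {\it One section, say $v_h$, has two side arms.} At least one of them is not matched. So $F_0$ has one component outside the boundary, and the other side arm of $v_h$ is matched with that of $v_1$. The two side arms of $v_h$ have coprime determinants, so the distribution of the three arms is determined. Also $h\le3$. If $h=3$, then $\Delta_1=\Delta_2$, because both equal the multiplicity of $v_2$ in $F_0$. All the $v_i$ with $i<h$ are created after $v_h$, so every $\lambda_i$ equals $1$. Now \eqref{edge} gives the $\rho_i$.

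(b) {\it $F_0$ contains two side arms.} Then $v_1$ and $v_h$ each carry one twig, and these twigs are matched. Lemma~\ref{toric} applies with $\Lambda$ the $(-1)$-curve between them, so $h=4$. The rays of $v_1$ and $v_4$ are opposite, and this gives
\[
e_2=-\frac{\alpha}{z_2}-\frac{\Delta_3}{\Delta_1\Delta_2},\qquad
e_3=-\frac{\alpha'}{z_3}-\frac{\Delta_1}{\Delta_2\Delta_3},\qquad
z_1\Delta_2=\rho_3\Delta_1+\lambda_2\Delta_3 .
\]
So $M_C$ determines $\alpha$ and $\alpha'$. If the ambiguity in Lemma~\ref{toric} gives two different solutions, the last equation forces $\Delta_1=\Delta_3$, and all the data are symmetric. In every case, \eqref{edge} then determines the splice diagram up to reflection.

(c) {\it $h\le3$ and each $v_i$ has one side arm.} If $h=3$, then either $F_0$ has one component outside the boundary and $\Delta_1=\Delta_2$, or the side arms of $v_1$ and $v_3$ are matched. We can therefore number the vertices for $D$ so that the side arms and the $\Delta_i$ agree with those for $C$.

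Put $z=z_1\cdots z_h$. Let $\delta_0>0$ be the determinant of the part of $\Gamma$ strictly between $v_1$ and $v_h$. It equals $\Delta_1$ if $h=2$, and $-e_2z_2\Delta_1\Delta_2$ if $h=3$. From $s=0$ and (F1) we get
\[
m_1+m_h=d^2,\qquad (m_1-z)(m_h-z)=z^2+z_1z_h\delta_0 .
\]
So $C$ and $D$ have the same set $\{m_1,m_h\}$. If $h=3$, we also have $-e_2m_2=m_1/\Delta_1+m_3/\Delta_2$.

Suppose that $m_1\ne m_h$ and that these numbers are exchanged for $D$. Then they have the same coefficient in \eqref{acampo} once $m_2$ is eliminated. For $h=2$ this says that $\gamma_1=\gamma_2$. For $h=3$, one of the equalities $\gamma_1=\gamma_3$ and $\Delta_1=\Delta_2$ is already known, so both hold. A twig has $\gamma_i<1$ and a tail has $\gamma_i>1$. Hence the side arms of $v_1$ and $v_h$ are twigs of equal determinant, and we may reverse the numbering for $D$.

Thus $m_1$ and $m_h$ are determined, and so are $\rho_1=(m_1-z)/z_1$ and $\lambda_h=(m_h-z)/z_h$. If $h=3$, then \eqref{edge} is a linear system for $\lambda_2,\rho_2$ with determinant $\delta_0\ne0$. This determines the splice diagram.
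\end{proof}

\section{The embedded topology}\label{sec:proof}

We now prove Theorem~\ref{main}, apart from the example in (3).

\begin{proof}[Proof of \rm(1)]
The degrees agree, and so do the total Milnor numbers by \eqref{b1}. This settles the cases where $d\le3$ or one of the curves is smooth. If one of the curves is special, we apply Proposition~\ref{two} or Proposition~\ref{branch}.

Otherwise the taut models have isomorphic weighted graphs, by Proposition~\ref{taut}. The plane containing $D$ is obtained from the taut model of $D$ by blowing up double points of the boundary and contracting boundary components. We perform the same operations on the taut model of $C$. The result is a smooth rational surface of Picard number one, so it is $\PP^2$. The boundary becomes a curve $D'$ with the combinatorics of $D$, and $U_{D'}\cong U_C$. If this isomorphism extends to $\PP^2$, we are done. If it does not, we apply Proposition~\ref{crem}.
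\end{proof}

\begin{proof}[Proof of \rm(2)]
By (1), the curves have the same combinatorics. Smooth curves of the same degree are isotopic, and rational curves with $s\ge-1$ are covered by Lemma~\ref{conn}. In the remaining cases, $B_C$ and $B_D$ become taut after we contract the curves over ordinary double points. This includes type (B) with $s\le-2$, to which the proof of Proposition~\ref{taut} applies without change. So the homeomorphism of exteriors extends to the two compact surfaces and maps boundary components to boundary components.

If it maps $\tC$ to $\tD$, it descends to a homeomorphism $(\PP^2,C)\to(\PP^2,D)$. If it does not, the isomorphism $U_C\cong U_{D'}$ constructed above contracts $C$. Its minimal resolution is then a tower, so $C$ is rational with one singular point. Since $s(C)\le-2$, Proposition~\ref{crem} shows that $C$ is exceptional.
\end{proof}

\begin{proof}[Proof of the first statement of \rm(3)]
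The statement is clear if the isomorphism extends to $\PP^2$. Otherwise $C$ is rational, and $s(C)\ge-1$ by Proposition~\ref{crem}. We conclude by (1) and Lemma~\ref{conn}.
\end{proof}

\begin{rmk}
The proof of Proposition~\ref{taut} also applies to the conic-line arrangements of \cite{ABSST}. Their components give vertices of valency at least four, while the exceptional curves have valency at most three. An orientation-preserving homeomorphism of exteriors would therefore extend to the plane. Hence the $\pi_1$-equivalent Zariski pair of that paper has different oriented exteriors.
\end{rmk}

\section{An exceptional pair and its splitting type}\label{sec:ex}

This section completes the proof of Theorem~\ref{main}. We first construct the curves from a rational elliptic surface and then distinguish them in a triple cover.

\subsection{Construction of the curves}

The pencil $x^2y+y^2z+z^2x=a\,xyz$ defines a rational elliptic surface. Its fiber at $a=\infty$ is a cycle $E+\Theta_1+\dots+\Theta_8$ of type $\mathrm I_9$. Its fiber $T$ at $a=3$ is irreducible with a node at $[1,1,1]$. Choose the labels so that one of the three exceptional sections meets $E$, and contract this section. On the resulting surface $Z_0$ we have $E^2=-1$, $T^2=1$ and $T\sim-K_{Z_0}$. The curve $T$ meets the cycle only at a point of $E$.

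Blow up the node of $T$, and then blow up six more times along one of its two branches, as in Orevkov's Cremona transformation \cite{Ore}. Call the resulting surface $Z$ and the exceptional curves $G_1,\dots,G_7$. Now $T^2=-9$, and $T,G_1,\dots,G_7$ form a cycle. Put
\[
B=E+\Theta_1+\dots+\Theta_8+T+G_1+\dots+G_6,\qquad U=Z\setminus B .
\]
The curve $G_7$ is not part of $B$. The surface $Z$ has Picard number $16$. We can contract the $15$ curves
\[
E,\ \Theta_8,\ \Theta_7,\ \dots,\ \Theta_2,\ T,\ G_1,\ \dots,\ G_6
\]
in this order, and we obtain $\PP^2$. Let $C$ be the image of $\Theta_1$. After the first eight contractions, $\Theta_1^2=\Theta_1\cdot T=9$. Hence $C^2=9+7\cdot81=24^2$.

Reversing the order of the $\Theta_i$ gives a second curve $D$ of degree $24$, the image of $\Theta_8$. By construction $U_C\cong U\cong U_D$. Both curves are exceptional, with two branches and $s=-2$, and $B$ is the taut model of each.

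\subsection{The splitting type}

\begin{prop}
No homeomorphism of $\PP^2$ that acts trivially on $H_2(\PP^2)$ maps $C$ to $D$. In particular, $C$ and $D$ are not ambient isotopic.
\end{prop}
\begin{proof}
Contracting $E,\Theta_8,\dots,\Theta_2$ on $Z_0$ maps $\Theta_1$ to a nodal cubic, whose total transform is $\sum_i i\Theta_i+9E$. Let $\omega$ be a primitive cube root of unity. A cube root of the equation of this cubic defines a triple cover that is unramified outside $\Theta=\bigcup_i\Theta_i$. Its character $\chi$ sends the meridian of $\Theta_i$ to $\omega^i$.

Contracting $\Theta$ on $Z_0$ gives a del Pezzo surface of Picard number one with an $A_8$ point, on which $T$ is ample. The triple cover of this surface is again a del Pezzo surface with Du Val singularities, so it is rational. The preimage of $T$ is ample, so it is connected. Consequently $\chi$ is nontrivial on the loop of the cycle $T,G_1,\dots,G_7$.

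Let $W\subset Z$ be the complement of a regular neighborhood of $\Theta$. Let $Y\to W$ be the triple cover, and let $\tau$ generate its deck group. On $H_2(Y;\ZZ)$ put
\[
\langle\xi,\eta\rangle=-\sum_{j=0}^2\omega^j\,(\xi\cdot\tau^j\eta).
\]
By the Hodge index theorem on a rational compactification of $Y$, this Hermitian form is positive semidefinite. Dividing by its kernel gives a positive definite $\ZZ[\omega]$-lattice $L$. Choose a lift $t$ of $T$, and lifts $g_1,\dots,g_7$ of $G_1,\dots,G_7$ that form a connected chain. The vectors $\varepsilon_i=g_i+\dots+g_7$ are orthonormal. The product
\[
\Pi=\langle t,g_1\rangle\langle g_1,g_2\rangle\cdots\langle g_6,g_7\rangle\langle g_7,t\rangle
\]
does not change when any of the eight vectors is multiplied by a unit. It records how the cycle splits in $Y$, and so $\Pi=\omega^{\pm1}$.

Suppose that a homeomorphism as in the statement exists. It gives an orientation-preserving homeomorphism of $U$ that takes the meridian of $\Theta_1$ to the meridian of $\Theta_8$ in the cyclic group $H_1(U)$. So it takes $\chi$ to $\bar\chi$. It also induces a self-equivalence of degree one of the pair $(X_C,M_C)$. After a homotopy, this is a homeomorphism on $M_C$.

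By Proposition~\ref{taut}, the map extends over the plumbed neighborhood of $B$. Every automorphism of the graph of $B$ preserves $\Theta$ and fixes $T,G_1,\dots,G_6$. We obtain a self-equivalence of degree one of $(W,\partial W)$. Its lift to $Y$ conjugates $\tau$ to $\tau^{-1}$. So the lift induces a bijection $f$ of $L$ with
\[
\langle f\xi,f\eta\rangle=\overline{\langle\xi,\eta\rangle},
\]
and $f$ multiplies each of $t,g_1,\dots,g_6$ by a unit.

The vector $fg_7$ has norm one. It is not orthogonal to $g_6=\varepsilon_6-\varepsilon_7$, and it is orthogonal to $g_5=\varepsilon_5-\varepsilon_6$. Since $L$ is integral and positive definite, $fg_7$ is a unit multiple of $\varepsilon_7=g_7$. Hence $\Pi=\overline{\Pi}$, a contradiction.
\end{proof}

\begin{rmk}
The node of $T$ is a solitary real point, so complex conjugation exchanges its branches. The inversion of the elliptic fibration also exchanges them, and it reverses the chain $\Theta$. The composite is an antiholomorphic involution of $(Z,B)$ that exchanges $\Theta_1$ and $\Theta_8$. So $D$ is projectively equivalent to the complex conjugate of $C$, and the two curves do not form a Zariski pair.
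\end{rmk}

\end{document}
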